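\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,times,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{set}[thm]{Setting}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}{\par\smallskip\noindent\emph{Proof.}}{\hfill$\square$\par\medskip}
\newenvironment{pf*}[1]{\par\smallskip\noindent\emph{#1.}}{\hfill$\square$\par\medskip}
\def\bA{\mathbb A}
\def\bG{\mathbb G}
\def\bZ{\mathbb Z}
\def\cE{\mathscr E}
\def\cH{\mathscr H}
\def\cO{\mathscr O}
\def\cP{\mathscr P}
\def\fT{\mathfrak T}
\def\fm{\mathfrak m}
\def\sH{\mathsf H}
\def\KGL{\mathrm{KGL}}
\def\SH{\mathrm{SH}}
\def\Spec{\mathrm{Spec}}
\def\cl{\mathrm{cl}}
\def\et{\text{\rm\'et}}
\def\Zar{\mathrm{Zar}}
\def\sm{\mathrm{sm}}
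\def\BM{\mathrm{BM}}
\def\dlog{d\mathrm{log}}
\def\lra{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}
\begin{document}
\title{On Bloch's cycle complex and $p$-adic vanishing cycles\\ of regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sect1}

Let $K$ be a discrete valuation field of mixed characteristic $(0,p)$ with valuation ring $O_K$. Let $X$ be a regular scheme, flat, separated and of finite type over $O_K$, and let $Y$ be its reduced special fiber:
\[ X_K \overset{j}{\lra} X \overset{i}{\longleftarrow} Y. \]
The sheaves of $p$-adic vanishing cycles $M_n^q:=i^*R^qj_*\mu_{p^n}^{\otimes q}$ have been computed under strong hypotheses on $Y$. They are generated by symbols when $X$ is smooth (Bloch and Kato \cite{BK}), when $X$ is semistable (Hyodo \cite{H}), and when $X$ is quasi-log smooth and $\mu_p\subset K$ (Saito and Sato \cite{SS}). For $q=1$ no hypothesis on $Y$ is needed. The local rings of $X$ are factorial, so there is an exact sequence
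\begin{equation}\label{eq1-1}
0\lra i^*\cO_X^\times/p^n\lra M_n^1\lra \bigoplus_{y\in Y^0} i_{y*}\bZ/p^n\lra 0,
\end{equation}
where $Y^a$ is the set of points of codimension $a$ on $Y$. Factoriality is also the reason why Bloch's cycle complex $\bZ(1)$ is $\bG_m[-1]$.

The expected generalization to higher weights is a conjecture of Beilinson--Lichtenbaum type. Let $\bZ(r)$ be Bloch's cycle complex, let $\fT_n(r)$ be the $p$-adic \'etale Tate twist, and let $\varepsilon:X_\et\to X_\Zar$ be the change of sites. Sato conjectured (\cite{Sa} Conjecture 1.4.1) that
\begin{equation}\label{eq1-2}
\bZ/p^n(r)_\et\cong \fT_n(r)\qquad\hbox{and}\qquad \bZ/p^n(r)_\Zar\cong \tau_{\le r}R\varepsilon_*\fT_n(r).
\end{equation}
He constructed $\fT_n(r)$ from $M_n^r$ for semistable families. Bhatt and Mathew \cite{BM} identified it with the syntomic complex of \cite{BL}, which exists on every scheme, so \eqref{eq1-2} makes sense for all regular $X$. The main result of this paper proves \eqref{eq1-2} when $\dim(X)\le p+1$, with no condition on the singularities of $Y$, on the multiplicities, on the ramification of $K$ or on $r$. In every dimension it proves the first isomorphism up to bounded torsion.

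The invariant $\delta(X)\le\dim(X)$ and the function $w$ below are given in Definition \ref{def1}. We have $w(d)=0$ for $d\le p+1$.

\begin{thm}\label{thm1-1}
Let $r\ge 0$ and $n\ge 1$.
\begin{enumerate}
\item[{\rm(1)}] The isomorphism $\mu_{p^n}^{\otimes r}\cong\bZ/p^n(r)_\et$ on $X_K$ extends uniquely to a morphism
\[ \gamma:\fT_n(r)\lra \bZ/p^n(r)_\et\qquad\hbox{in }\; D(X_\et). \]
The cohomology sheaves of its cone are killed by $p^{2w(\delta(X))}$. In particular, $\gamma$ is an isomorphism if $\delta(X)\le p+1$.
\item[{\rm(2)}] If $\dim(X)\le p+1$, then $\bZ/p^n(r)_\Zar\cong\tau_{\le r}R\varepsilon_*\fT_n(r)$.
\end{enumerate}
\end{thm}

Thus \eqref{eq1-2} holds for every $p$ on all regular arithmetic surfaces and threefolds. For $p\le\delta(X)-2$ we obtain only the bound in (1), and we do not settle the conjecture in that range. The theorem rests on the following analogue of factoriality for higher Chow groups.

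\begin{thm}[Theorem \ref{thm5}]\label{thm1-2}
Let $A$ be a local ring of $X$ at a point of $Y$, and put $d:=\dim(A)$. Then
\[ p^{w(d)}\cdot \mathrm{CH}^r(A,m)\otimes\bZ_{(p)}=0\qquad\hbox{for all }\; r>m. \]
\end{thm}

As for vanishing cycles, let $FM_n^q\subset M_n^q$ be the subsheaf generated by symbols of units of $\cO_X$, and put
\[ \nu_{Y,n}^{q-1}:=\mathrm{Ker}\Big(\bigoplus_{y\in Y^0}i_{y*}W_n\Omega^{q-1}_{y,\log}\lra\bigoplus_{y\in Y^1}i_{y*}W_n\Omega^{q-2}_{y,\log}\Big), \]
where the arrow is the residue map. The sequence \eqref{eq1-1} then extends to all degrees.

\begin{cor}\label{cor1-3}
If $\delta(X)\le p+1$, there is an exact sequence on $Y_\et$ for any $q\ge 1$
\[ 0\lra FM_n^q\lra M_n^q\overset{\partial}{\lra}\nu_{Y,n}^{q-1}\lra 0. \]
For arbitrary $X$, the cohomology sheaves of this complex are killed by $p^{2w(\delta(X))}$.
\end{cor}

In particular, when $\delta(X)\le p+1$, the cokernel of the symbol map studied in \cite{SS} is $\nu_{Y,n}^{q-1}$ modulo the residues of symbols. It can be non-zero (Example \ref{ex6}).

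In his paper \cite{Ge}, Geisser proved \eqref{eq1-2} for smooth $X$. His key step is the vanishing of $\mathrm{CH}^r(A,m)$ for $r>m$, which he obtains by the method of Gillet and Levine \cite{GiL} for Gersten's conjecture. Zhong \cite{Z} compared the two complexes on semistable families, assuming this vanishing. Gersten's conjecture cannot serve as a route to the general case, since it fails for ramified regular local rings of dimension two (\cite{F}, \cite{OA}). Bouis \cite{Bo1} has proved a Beilinson--Lichtenbaum theorem on regular schemes for his motivic cohomology, which is defined without algebraic cycles. With rational coefficients, Theorem \ref{thm1-2} corresponds to Soul\'e's bound on the Adams weights in the $K$-theory of a local ring \cite{So}.

We prove Theorem \ref{thm1-2} by comparing two filtrations on the spectrum $K(A)$. The first has Bloch's complexes as graded pieces. The second comes from a theorem of Bhatt and Lurie, which writes $K(A)$ as a colimit of the $K$-theories of smooth algebras. Its graded pieces are the `lisse' motivic complexes of \cite{EM}, \cite{BEM} and \cite{Bo1}. Let $C(r)$ be the cone of the comparison map in weight $r$. The theorem of Bhatt and Mathew on vanishing cycles bounds $C(r)$ from below, and the coniveau filtration bounds it from above. The outcome is that $C(r)\otimes\bZ_{(p)}$ lives in the degrees $r+1,\dots,r+d-1$, a range whose length does not depend on $r$. These complexes form a spectral sequence converging to zero, and the Adams operations show that a non-zero differential raises (degree)${}-{}$(weight) by at least $p$. For $d\le p+1$ there is no room for such a differential.

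The treatment of low degrees by rigidity follows \cite{EM} and \cite{Bo2}, where lisse motivic cohomology is compared with the theories of those papers. The use of Adams operations to bound denominators goes back to \cite{So} and \cite{GS}.

\begin{defn}\label{def1}
{\rm\begin{enumerate}
\item[(1)] We put $w(d):=0$ for $d\le 3$. For $d\ge 3$ we put
\[ w(d):=\sum_{s\ge 0}\Big\lfloor\frac{d-3}{p^s(p-1)}\Big\rfloor+\begin{cases}0&(p\ne 2)\\ \lfloor (d-3)/2\rfloor&(p=2).\end{cases} \]
\item[(2)] We write $\delta(X)$ for the least integer $\delta$ such that, \'etale locally around each point of $Y$, the scheme $X$ is smooth over a regular flat $O_K$-scheme of finite type of dimension $\le\delta$.
\end{enumerate}}
\end{defn}
For example, $\delta(X)\le a$ for the quasi-log smooth scheme
\[ X=\Spec\big(O_K[T_1,\dots,T_N]/(T_1^{e_1}\cdots T_a^{e_a}-\pi)\big), \]
where $\pi$ is a prime element of $O_K$, whatever $N$ and the $e_\lambda\ge 1$ are.

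\begin{set}\label{set1}
$X$ and $Y$ are as above. $A$ is the local ring of $X$ at a point of $Y$, with residue field $\kappa$ and of dimension $d\ge 1$. We do not assume that $O_K$ is henselian or that its residue field is perfect.
\end{set}

\section{Cycle complexes and syntomic complexes}\label{sect2}

Let the notation be as in Setting \ref{set1}. For an equidimensional scheme $U$ essentially of finite type over $O_K$, put $\bZ(r)(U):=z^r(U,2r-\bullet)$, so that $H^i(U,\bZ(r))=\mathrm{CH}^r(U,2r-i)$. This complex is zero for $r<0$. We extend the notation to pro-\'etale $U$-schemes by passing to the limit. For a ring $R$, put
\[ \fT_n(r)(R):=R\Gamma_\et(R,\fT_n(r)),\qquad G_n(r)(R):=R\Gamma_\et(R[1/p],\mu_{p^n}^{\otimes r}). \]
We recall what we need about these complexes.

\begin{fact}\label{fact2-1}
\begin{enumerate}
\item[{\rm(1)}] {\rm(\cite{Le} Theorem 1.7, \cite{Ge} Theorem 3.2)} For a closed subscheme $Z\subset U$ of pure codimension $c$, there is a distinguished triangle
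\[ \bZ(r-c)(Z)[-2c]\lra\bZ(r)(U)\lra\bZ(r)(U\smallsetminus Z)\lra. \]
Hence there is a coniveau spectral sequence
\[ E_1^{a,b}=\bigoplus_{u\in U^a}H^{b-a}(u,\bZ(r-a))\Longrightarrow H^{a+b}(U,\bZ(r)), \]
and likewise with coefficients in $\bZ/p^n$.
\item[{\rm(2)}] For a field $F$, we have $H^i(F,\bZ(r))=0$ for $i>r$. If $F$ has characteristic $p$, then $H^i(F,\bZ/p^n(r))$ is $W_n\Omega^r_{F,\log}$ for $i=r$, and zero otherwise {\rm(\cite{GL1})}. The differentials $d_1$ in {\rm(1)} between such groups are the residue maps, up to sign.
\item[{\rm(3)}] {\rm(\cite{GL2}, \cite{V})} If $U$ is essentially smooth over $K$, then $\bZ/p^n(r)_\et\cong\mu_{p^n}^{\otimes r}$ on $U$, and the induced map $H^i(U,\bZ/p^n(r))\to H^i_\et(U,\mu_{p^n}^{\otimes r})$ is bijective for $i\le r$.
\item[{\rm(4)}] {\rm(\cite{Ge} Corollary 4.4)} If $R$ is a local ring of a smooth scheme over a discrete valuation ring of mixed characteristic, then $H^i(R,\bZ(r))=0$ for $i>r$.
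\end{enumerate}
\end{fact}
Since $X_K$ is smooth over $K$, restriction to the generic fiber and (3) define a map
\[ \cl:\bZ/p^n(r)(A)\lra G_n(r)(A). \]

\begin{fact}\label{fact2-2}
\begin{enumerate}
\item[{\rm(1)}] {\rm(\cite{BM} Theorem 1.8)} On a regular scheme flat over $\bZ$, the complex $\fT_n(r)$ is concentrated in degrees $\le r$. The map $\fT_n(r)\to Rj_*\mu_{p^n}^{\otimes r}$ is bijective on $\cH^i$ for $i<r$. It is injective on $\cH^r$, with image generated by symbols of units.

In particular, for a regular ring $R$ flat over $\bZ$, the map $\fT_n(r)(R)\to G_n(r)(R)$ is bijective on $H^i$ for $i<r$ and injective on $H^r$.
\item[{\rm(2)}] {\rm(\cite{BL} Proposition 8.4.10, Corollary 8.4.11)} The functor $R\mapsto\fT_n(r)(R)$ commutes with filtered colimits and is left Kan extended from smooth $\bZ$-algebras.
\item[{\rm(3)}] For a henselian pair $(R,I)$, the fiber of $\fT_n(r)(R)\to\fT_n(r)(R/I)$ is concentrated in degrees $\le r$.
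\item[{\rm(4)}] {\rm(\cite{Ge} Theorems 1.2 and 1.3, \cite{BM} \S1.2)} If $R$ is a local ring of a smooth $O_K$-scheme, then $H^r(R,\bZ/p^n(r))$ and $H^r(\fT_n(r)(R))$ have the same image in $H^r(G_n(r)(R))$.
\end{enumerate}
\end{fact}
For the syntomic cohomology of the $p$-adic completion, (3) is \cite{AMMN} Theorem 5.2. The fiber of the map from $\fT_n(r)(R)$ to that cohomology is $R\Gamma_\et(R,j_!\mu_{p^n}^{\otimes r})$, which is invariant for henselian pairs by \cite{Ga}. This gives (3) as stated (cf.\ \cite{Bo2} \S2.1).

\begin{lem}\label{lem2}
\begin{enumerate}
\item[{\rm(1)}] We have $H^i(A,\bZ(r))=0$ for $i\ge r+d$.
\item[{\rm(2)}] The map $\cl$ is bijective on $H^i$ for $i<r$, and there is an exact sequence
\[ 0\to H^r(A,\bZ/p^n(r))\overset{\cl}{\to}H^r(G_n(r)(A))\overset{\partial}{\to}\nu^{r-1}_{Y,n}(Y_A)\to H^{r+1}(A,\bZ/p^n(r)), \]
where $Y_A:=Y\times_X\Spec(A)$.
\end{enumerate}
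\end{lem}
\begin{pf}
(1) In the coniveau spectral sequence of $A$, the term $E_1^{a,b}$ is zero unless $a\le d$ and $b\le r$. This proves the assertion for $i>r+d$, and shows that $H^{r+d}(A,\bZ(r))$ is the image of $H^{r-d}(\kappa,\bZ(r-d))$ under push-forward.

The ring $A$ has a quotient $O$ which is a discrete valuation ring of mixed characteristic. Indeed, suppose $d\ge 2$, and let $x_1,x_2$ be part of a regular system of parameters. The elements $x_1-x_2^N$ with $N\ge 2$ generate distinct primes of height one, so one of these primes does not contain $p$. The quotient by it is regular, and we conclude by induction on $d$.

The push-forward from $\kappa$ factors through $H^{r-d+2}(O,\bZ(r-d+1))$. This group is zero by Fact \ref{fact2-1}\,(4), applied to $O$ over itself.

(2) By Fact \ref{fact2-1}\,(2), the coniveau spectral sequence for $\bZ/p^n(r-1)$ on $Y_A$ is concentrated in the row $b=r-1$. Hence $H^i(Y_A,\bZ/p^n(r-1))$ is zero for $i<r-1$ and is $\nu^{r-1}_{Y,n}(Y_A)$ for $i=r-1$. The assertion follows from the localization triangle for $Y_A\subset\Spec(A)$ and Fact \ref{fact2-1}\,(3).
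\end{pf}

\section{Approximation by smooth algebras}\label{sect3}

Let $\SH(O_K)$ be the stable $\infty$-category of motivic spectra over $O_K$. For $E\in\SH(O_K)$ and an $O_K$-scheme $U$, we write $E_U$ for the pull-back of $E$ and $E(U)$ for the spectrum of maps from the unit to $E_U$. As a functor on $O_K$-algebras, $E(-)$ commutes with filtered colimits. All colimits are homotopy colimits. For spectra we write $H^i$ for $\pi_{-i}$, and $\tau_{\le r}$, $\tau_{>r}$ refer to this cohomological degree. A spectrum is $r$-connective if $\pi_m=0$ for $m<r$.

Let $\cdots\to f_{r+1}\to f_r\to\cdots\to\KGL$ be the slice tower of the $K$-theory spectrum, and define $\sH(r)$ by $\sH(r)[2r]:=f_r/f_{r+1}$. Bott periodicity gives $\Sigma^{2,1}f_r\simeq f_{r+1}$.

\begin{fact}\label{fact3}
\begin{enumerate}
\item[{\rm(1)}] {\rm(\cite{CD} \S13, Theorem 13.6.3)} We have $\KGL(U)\simeq K(U)$, naturally in regular schemes $U$. For a closed immersion $\iota:Z\to U$ of regular schemes, $\iota^!\KGL_U$ is a free $\KGL_Z$-module of rank one.
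\item[{\rm(2)}] {\rm(\cite{Ba} Theorem 1.1, \cite{BH} Theorem B.4, \cite{Sp} \S7)} The spectrum $\sH(0)$ is the zeroth slice of the unit, and is Spitzweck's motivic cohomology spectrum. For $U$ smooth over $O_K$, we have $\sH(r)(U)\simeq\bZ(r)(U)$, compatibly with \'etale pull-back.
\item[{\rm(3)}] {\rm(\cite{BEM} Theorem 1.1\,(1))} For $U$ smooth over $O_K$, we have $f_0(U)\simeq K(U)$, and $f_r(U)$ is $(r-\dim(U))$-connective for $r\ge 0$.
\item[{\rm(4)}] {\rm(Bhatt--Lurie, see \cite{EHKSY} Example A.0.6)} Connective $K$-theory of $O_K$-algebras is left Kan extended from smooth $O_K$-algebras.
\end{enumerate}
\end{fact}

On the category of all smooth $K$-schemes, the \'etale sheafification of $\sH(r)/p^n$ is $\mu_{p^n}^{\otimes r}$. We thus obtain a map
\[ \rho:\sH(r)(R)/p^n\lra G_n(r)(R), \]
natural in $O_K$-algebras $R$ for which $R[1/p]$ is ind-smooth over $K$. An automorphism of $\mu_{p^n}^{\otimes r}$ over a connected scheme is a unit of $\bZ/p^n$. So for a local ring of a smooth $O_K$-scheme, $\rho$ and $\cl$ agree up to a unit under Fact \ref{fact3}\,(2).

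\begin{defn}
{\rm\begin{enumerate}
\item[(1)] Let $\cP$ be the category of smooth $O_K$-algebras $P$ equipped with an $O_K$-homomorphism $P\to A$. For $E\in\SH(O_K)$, put
\[ E^\sm(A):=\colim_{P\in\cP}E(P). \]
There is a natural map $E^\sm(A)\to E(A)$.
\item[(2)] Let $\cP'\subset\cP$ be the full subcategory of those $P$ for which $A$ is a localization of a quotient of $P$. For $P\in\cP'$, let $P^\sharp$ be the filtered colimit of all \'etale $P$-algebras equipped with a $P$-homomorphism to $A$.
\end{enumerate}}
\end{defn}
If $\mathfrak p\subset P$ is the preimage of the maximal ideal of $A$, then $P^\sharp$ is the henselization of $P_{\mathfrak p}$ along the kernel of $P_{\mathfrak p}\to A$. Thus $P^\sharp$ is a regular local ring, it is a filtered colimit of local rings of smooth $O_K$-schemes, and $P^\sharp\to A$ is surjective with henselian kernel.

\begin{lem}\label{lem3}
The nerve of $\cP'$ is contractible. If a functor $F$ from $O_K$-algebras to spectra commutes with filtered colimits, then
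\[ \colim_{P\in\cP}F(P)\simeq\colim_{P\in\cP'}F(P)\simeq\colim_{P\in\cP'}F(P^\sharp). \]
\end{lem}
\begin{pf}
Fix $Q_0\in\cP'$ and let $P\in\cP$. For $(P\to Q)$ in the comma category $P/\cP'$, there are natural maps
\[ Q\lra Q\otimes_{O_K}Q_0\longleftarrow P\otimes_{O_K}Q_0. \]
They connect the identity of $P/\cP'$ with a constant functor, so $P/\cP'$ is contractible. This proves that $\cP'$ is cofinal in $\cP$. Taking $P=O_K$, we see that $\cP'$ is contractible.

Let $\cE$ be the category whose objects are the \'etale maps $P\to Q$ in $\cP'$. The functor $(P\to Q)\mapsto P$ is a cocartesian fibration, by base change. Its fibers are filtered, and the colimit of $Q$ over the fiber at $P$ is $P^\sharp$. Hence $\colim_\cE F(Q)\simeq\colim_{\cP'}F(P^\sharp)$. On the other hand, $Q\mapsto(Q=Q)$ is right adjoint to $(P\to Q)\mapsto Q$, and is therefore cofinal. Hence $\colim_\cE F(Q)\simeq\colim_{\cP'}F(Q)$.
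\end{pf}

The following description is essentially contained in \cite{BEM} and \cite{Bo2}. We include the proof because the compatibility with $\rho$ is needed later.

\begin{thm}\label{thm3}
Let $r\ge 0$.
\begin{enumerate}
\item[{\rm(1)}] The spectrum $\sH(r)^\sm(A)$ is concentrated in degrees $\le r$, and $f_r^\sm(A)$ is $r$-connective.
\item[{\rm(2)}] There is an equivalence
\[ \sH(r)^\sm(A)/p^n\simeq\tau_{\le r}\,\fT_n(r)(A), \]
under which $\rho$ corresponds to the natural map to $G_n(r)(A)$.
\end{enumerate}
\end{thm}
\begin{pf}
(1) Let $R$ be a local ring of a smooth $O_K$-scheme. By Facts \ref{fact2-1}\,(4) and \ref{fact3}\,(2), $\sH(s)(R)[2s]$ is $s$-connective for every $s$. By Fact \ref{fact3}\,(3), $f_N(R)$ is $r$-connective for large $N$. Hence $f_r(R)$ is $r$-connective. These properties pass to $P^\sharp$, and then to the colimit over $\cP'$. We conclude by Lemma \ref{lem3}.

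(2) Consider the following two maps of functors in $P\in\cP'$:
\[ \sH(r)(P^\sharp)/p^n\overset{\rho}{\lra}\tau_{\le r}G_n(r)(P^\sharp)\longleftarrow\tau_{\le r}\fT_n(r)(P^\sharp). \]
All terms lie in degrees $\le r$. Both maps are bijective on $H^i$ for $i<r$ and injective on $H^r$, by Lemma \ref{lem2}\,(2) for smooth schemes and by Fact \ref{fact2-2}\,(1). They have the same image $N(P^\sharp)$ in $H^r$ by Fact \ref{fact2-2}\,(4). Therefore each outer term is, functorially in $P$, the fiber of
\[ \tau_{\le r}G_n(r)(P^\sharp)\lra\big(H^r(G_n(r)(P^\sharp))/N(P^\sharp)\big)[-r]. \]
By Lemma \ref{lem3} we obtain an equivalence over $G_n(r)(A)$
\[ \sH(r)^\sm(A)/p^n\simeq\colim_{P\in\cP'}\tau_{\le r}\fT_n(r)(P^\sharp). \]

It remains to compute the right hand side. For a smooth $\bZ$-algebra $P_0$, we have $\mathrm{Hom}_\bZ(P_0,-)=\mathrm{Hom}_{O_K}(P_0\otimes O_K,-)$ on $O_K$-algebras. So Fact \ref{fact2-2}\,(2) implies that $\fT_n(r)(-)$ is left Kan extended from smooth $O_K$-algebras, and Lemma \ref{lem3} gives
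\[ \colim_{P\in\cP'}\fT_n(r)(P^\sharp)\simeq\fT_n(r)(A). \]
By Fact \ref{fact2-2}\,(3), the map $\tau_{>r}\fT_n(r)(P^\sharp)\to\tau_{>r}\fT_n(r)(A)$ is an equivalence for each $P$. Since $\cP'$ is contractible, it remains an equivalence after taking the colimit. Passing to fibers, we obtain $\colim\tau_{\le r}\fT_n(r)(P^\sharp)\simeq\tau_{\le r}\fT_n(r)(A)$.
\end{pf}

\section{The comparison map}\label{sect4}

Write $A=S/(g_1,\dots,g_c)$, where $S$ is a local ring of a smooth $O_K$-scheme and $g_1,\dots,g_c$ is part of a regular system of parameters of $S$. Put $T:=\Spec(S)$ and $Z:=\Spec(A)$. Let $\iota:Z\to T$ be the closed immersion. It is the base change of the zero section $z$ along
\[ g=(g_1,\dots,g_c):T\lra\bA^c_{O_K}. \]
For $E\in\SH(O_K)$, homotopy purity gives $\Sigma^{2c,c}z^!E_{\bA^c}\simeq E$. The base change transformation for this square is therefore a map
\begin{equation}\label{eq4-1}
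E_Z\lra\Sigma^{2c,c}\iota^!E_T
\end{equation}
(cf.\ \cite{DJK}). It is natural in $E$, and it is a map of $E_Z$-modules if $E$ is a ring spectrum. Since $K$ has characteristic $0$, the map $g$ is essentially smooth along $Z_K$. Hence \eqref{eq4-1} is an equivalence over $Z_K$.

\begin{defn}
{\rm We define $E^\BM(A)$ as the spectrum of global sections of $\Sigma^{2c,c}\iota^!E_T$, that is, the fiber of
\[ (\Sigma^{2c,c}E)(T)\lra(\Sigma^{2c,c}E)(T\smallsetminus Z). \]
Let $\theta_E$ be the composite $E^\sm(A)\to E(A)\to E^\BM(A)$, where the second arrow is induced by \eqref{eq4-1}. Let $\Phi(E)$ be the cofiber of $\theta_E$.}
\end{defn}
The functor $\Phi$ from $\SH(O_K)$ to spectra is exact and commutes with filtered colimits.

\begin{lem}\label{lem4}
\begin{enumerate}
\item[{\rm(1)}] We have $\sH(r)^\BM(A)\simeq\bZ(r)(A)$ for all $r$. For $r\ge0$, the composite
\[ \sH(r)^\sm(A)/p^n\overset{\theta}{\lra}\bZ/p^n(r)(A)\overset{\cl}{\lra}G_n(r)(A) \]
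agrees with $\rho$ up to a unit of $\bZ/p^n$.
\item[{\rm(2)}] We have $\Phi(f_0)=0$.
\item[{\rm(3)}] There is an integer $e$ such that $\Phi(f_r)$ is $(r-e)$-connective for all $r\ge0$.
\end{enumerate}
\end{lem}
\begin{pf}
(1) We have $\Sigma^{2c,c}\sH(r)\simeq\sH(r+c)[2c]$. The first assertion follows from Fact \ref{fact3}\,(2) for $T$ and $T\smallsetminus Z$, together with Fact \ref{fact2-1}\,(1).

This identification and \eqref{eq4-1} are compatible with \'etale base change on $T$. Over $K$ they give an equivalence between the presheaves
\[ T'\longmapsto\sH(r)(Z\times_TT')\qquad\hbox{and}\qquad T'\longmapsto\bZ(r)(Z\times_TT') \]
on \'etale $T_K$-schemes. Reducing modulo $p^n$ and sheafifying, we obtain an automorphism of $\mu_{p^n}^{\otimes r}$ on $Z_K$ which carries $\rho$ to $\cl\circ\theta$. Since $Z_K$ is connected, this automorphism is a unit.

(2) As $A$ is regular, $K(A)$ is connective, and $\KGL^\sm(A)\to\KGL(A)$ is an equivalence by Fact \ref{fact3}\,(4). By Fact \ref{fact3}\,(1) and Bott periodicity, the map \eqref{eq4-1} for $E=\KGL$ is a map between free $\KGL_Z$-modules of rank one. It is thus given by an element of $K_0(A)=\bZ$. This element becomes a unit over the fraction field of $A$, so it is $\pm1$. Hence $\Phi(\KGL)=0$.

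By Fact \ref{fact3}\,(3), we have $f_0^\sm(A)\simeq\KGL^\sm(A)$ and $f_{-c}^\BM(A)\simeq\KGL^\BM(A)$. By (1), $\sH(r)^\BM(A)=0$ for $r<0$, so that $f_0^\BM(A)\simeq f_{-c}^\BM(A)$. Therefore $\Phi(f_0)\simeq\Phi(\KGL)=0$.

(3) This follows from Theorem \ref{thm3}\,(1) for $f_r^\sm(A)$. For $f_r^\BM(A)$ it follows from Fact \ref{fact3}\,(3), applied to the open subschemes of a fixed smooth scheme of which $S$ is a local ring.
\end{pf}

\begin{cor}\label{cor4}
We have $H^i(\Phi(\sH(r))/p)=0$ for $i<r$.
\end{cor}
\begin{pf}
Consider the composite in Lemma \ref{lem4}\,(1) with $n=1$. It is bijective on $H^i$ for $i<r$ and injective on $H^r$, by Theorem \ref{thm3}\,(2) and Fact \ref{fact2-2}\,(1). The map $\cl$ is bijective on $H^i$ for $i<r$ by Lemma \ref{lem2}\,(2). Hence $\theta$ modulo $p$ is bijective on $H^i$ for $i<r$ and injective on $H^r$.
\end{pf}

\section{Vanishing above the weight}\label{sect5}

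In this section we prove the local form of the main result. Its part (2) is Theorem \ref{thm1-2}.

\begin{thm}\label{thm5}
Let $A$ be as in Setting {\rm\ref{set1}}, and let $r\ge0$.
\begin{enumerate}
\item[{\rm(1)}] The map $\theta$ induces an equivalence $\sH(r)^\sm(A)_{(p)}\simeq\tau_{\le r}\,\bZ(r)(A)_{(p)}$.
\item[{\rm(2)}] For $i>r$, the group $H^i(A,\bZ(r))_{(p)}$ is killed by $p^{w(d)}$.
\item[{\rm(3)}] There is an exact sequence
\[ 0\lra H^r(\fT_n(r)(A))\lra H^r(A,\bZ/p^n(r))\lra H^{r+1}(A,\bZ(r))[p^n]\lra 0, \]
whose first arrow is an inclusion of subgroups of $H^r(G_n(r)(A))$.
\end{enumerate}
\end{thm}
\begin{pf}
Put $C(r):=\Phi(\sH(r))_{(p)}$ and
\[ E_1(l,r):=H^{r+l}(C(r))\qquad(l\in\bZ,\ r\ge0). \]
The tower $\{\Phi(f_r)_{(p)}\}_{r\ge0}$ has graded pieces $C(r)[2r]$, and $E_1(l,r)=\pi_{r-l}(C(r)[2r])$. The differentials of its spectral sequence lower the homotopy degree by one, so they have the form
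\begin{equation}\label{eq5-1}
d_s:E_s(l,r)\lra E_s(l+s+1,\,r+s)\qquad(s\ge1).
\end{equation}
By Lemma \ref{lem4}\,(3), only finitely many terms are non-zero in each homotopy degree, and the spectral sequence converges. By Lemma \ref{lem4}\,(2), its abutment is zero. Consequently:
\begin{enumerate}
\item[(a)] {\it The group $E_1(l,r)$ has a finite filtration whose graded quotients are the images of the differentials leaving $(l,r)$ and the images of the differentials arriving at $(l,r)$.}
\end{enumerate}

Let $a>1$ be a primitive root modulo $p^2$ if $p$ is odd, and let $a=3$ if $p=2$. We next show:
\begin{enumerate}
\item[(b)] {\it The image of $d_s$ is killed by $a^s-1$.}
\end{enumerate}
The Adams operation $\psi^a$ is a ring endomorphism of $\KGL_{(p)}$ which multiplies the Bott element $\beta$ by $a$ (\cite{Ri} \S5.3). It acts on the slice tower by functoriality. Since $\sH(0)$ is the zeroth slice of the unit, the endomorphism ring of $\sH(r)_{(p)}$ is $H^0(O_K,\bZ(0))_{(p)}=\bZ_{(p)}$. Evaluating on $\beta^r$, we see that $\psi^a$ acts on $\sH(r)_{(p)}$ as $a^r$. Hence $\psi^a$ acts on the spectral sequence, and its action on $E_s(l,r)$ is multiplication by $a^r$. As it commutes with $d_s$ and $a$ is a unit of $\bZ_{(p)}$, we obtain (b).

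We now bound the range of $l$:
\begin{enumerate}
\item[(c)] {\it We have $E_1(l,r)=0$ unless $1\le l\le d-1$. For $l\ge1$, we have $E_1(l,r)\cong H^{r+l}(A,\bZ(r))_{(p)}$.}
\end{enumerate}
By (a) and (b), each $E_1(l,r)$ is a $p$-primary torsion group. Its subgroup of elements killed by $p$ is a quotient of $H^{r+l-1}(C(r)/p)$, which is zero for $l\le0$ by Corollary \ref{cor4}. Hence $E_1(l,r)=0$ for $l\le0$. For $l\ge1$, the stated isomorphism follows from the triangle
\[ \sH(r)^\sm(A)_{(p)}\lra\bZ(r)(A)_{(p)}\lra C(r)\lra \]
and Theorem \ref{thm3}\,(1). The vanishing for $l\ge d$ is then Lemma \ref{lem2}\,(1). This proves (c). In the same triangle the first term lies in degrees $\le r$ and the third in degrees $>r$, so we also obtain (1).

We prove (2). Let $1\le l\le d-1$. By (c) and \eqref{eq5-1}, a differential $d_s$ leaving $(l,r)$ vanishes unless $s\le u:=\max(0,d-2-l)$. A differential $d_s$ arriving at $(l,r)$ vanishes unless $s\le v:=\max(0,l-2)$. By (a) and (b), the group $E_1(l,r)$ is killed by
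\[ \prod_{s=1}^{u}(a^s-1)\cdot\prod_{s=1}^{v}(a^s-1). \]
We have $u+v\le\max(0,d-3)$. Since Gaussian binomial coefficients are integers, this product divides $\prod_{s=1}^{d-3}(a^s-1)$.

For odd $p$, the $p$-adic valuation of $a^s-1$ is $1+v_p(s)$ if $p-1$ divides $s$, and $0$ otherwise. For $p=2$, it is $1$ if $s$ is odd, and $2+v_2(s)$ if $s$ is even. Summing over $1\le s\le d-3$, we get $w(d)$. This proves (2).

Finally, by (1) and Theorem \ref{thm3} we have
\[ H^r(A,\bZ(r))/p^n\cong H^r\big(\sH(r)^\sm(A)/p^n\big)\cong H^r(\fT_n(r)(A)). \]
By Lemma \ref{lem4}\,(1), the two outer groups have the same image in $H^r(G_n(r)(A))$. So (3) is the universal coefficient sequence for $H^r(A,\bZ/p^n(r))$.
\end{pf}

\section{Proof of Theorem \ref{thm1-1}}\label{sect6}

We first replace $\dim(X)$ with $\delta(X)$ for \'etale stalks, by the classical argument of Quillen and Gabber along the smooth directions.

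\begin{lem}\label{lem6}
Let $R$ be a strict henselization of $X$ at a point $x\in Y$. Then $H^i(R,\bZ(r))_{(p)}$ is killed by $p^{w(\delta(X))}$ for $i>r$.
\end{lem}
\begin{pf}
We may assume that there is an \'etale map $X\to\bA^N_{X_0}$, where $X_0$ is regular, flat and of finite type over $O_K$, of dimension $\le\delta(X)$. Let $x_0\in X_0$ be the image of $x$, and let $\fm_0$ be the maximal ideal of $\cO_{X_0,x_0}$. Then $\fm_0R$ is a prime ideal. Let $B$ be the localization of $R$ at this prime.

The ring $B$ is a filtered colimit of local rings of \'etale $X$-schemes at generic points of the fiber over $x_0$. These local rings have dimension $\le\delta(X)$, and $w$ is non-decreasing. By Theorem \ref{thm5}\,(2), it is therefore enough to show that
\[ H^i(R,\bZ(r))\lra H^i(B,\bZ(r)) \]
is injective. By Fact \ref{fact2-1}\,(1), a class in the kernel is a push-forward from $D:=\Spec(R/h)$ for some $h\notin\fm_0R$. We show that this push-forward map is zero. We may assume that $h$ is not a unit, which forces $N\ge1$.

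After replacing $X$ with an \'etale neighborhood of $x$, the element $h$ is a function on $X$ whose zero locus has dimension $\le N-1$ in the fiber over $x_0$. The image of that locus in $\bA^N_{x_0}$ lies in a hypersurface. After a substitution $t_b\mapsto t_b+t_N^{m_b}$ $(b<N)$ in the coordinates, this hypersurface is finite over $\bA^{N-1}_{x_0}$. Then $\{h=0\}$ is quasi-finite over $\bA^{N-1}_{X_0}$ at $x$. Hence $D$ is finite over the strict henselization $R'$ of $\bA^{N-1}_{X_0}$ at the image of $x$.

The closed point of $\Spec(R)$ maps to a point of $\bA^1_{R'}$ whose residue field is finite over that of $R'$, and so is separably closed. Thus $R$ is the henselization of $\bA^1_{R'}$ at this point. By Nakayama's lemma, $D\to\bA^1_{R'}$ is a closed immersion. Since $D$ is henselian, its inverse image in $\Spec(R)$ is $D$ itself. Therefore the push-forward from $D$ to $\Spec(R)$ is the push-forward to $\bA^1_{R'}$ followed by flat pull-back.

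Now $D\to\bA^1_{R'}$ is the composite of a section $D\to\bA^1_D$ and the finite map $\bA^1_D\to\bA^1_{R'}$. After a translation the section is the zero section. Push-forward along it is zero, because the product with the coordinate $\{t\}\in\mathrm{CH}^1(\bG_m,1)$ splits the boundary map for $\bG_m\times D\subset\bA^1_D$.
\end{pf}

\begin{pf*}{Proof of Theorem \ref{thm1-1}}
(1) By adjunction, we look for a lift of the natural map $t:\fT_n(r)\to Rj_*\mu_{p^n}^{\otimes r}$ along
\[ \cl:\bZ/p^n(r)_\et\lra Rj_*\mu_{p^n}^{\otimes r}. \]
Let $Q$ be the cone of $\cl$. It is supported on $Y$, and it lies in degrees $\ge r$ by Lemma \ref{lem2}\,(2), applied to all \'etale $X$-schemes. The complex $\fT_n(r)$ lies in degrees $\le r$. Hence
\[ \mathrm{Hom}(\fT_n(r),Q[-1])=0,\qquad\mathrm{Hom}(\fT_n(r),Q)=\mathrm{Hom}(\cH^r(\fT_n(r)),\cH^r(Q)). \]
The first equality shows that a lift is unique. By Theorem \ref{thm5}\,(3), the image of $\cH^r(t)$ is contained in that of $\cH^r(\cl)$. So the second equality shows that a lift $\gamma$ exists.

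By Fact \ref{fact2-2}\,(1) and Lemma \ref{lem2}\,(2), $\gamma$ is bijective on $\cH^i$ for $i<r$ and injective on $\cH^r$. Its cone is supported on $Y$. Let $R$ be a strict henselization at a point of $Y$. By Theorem \ref{thm5}\,(3), the stalk of the cone at $R$ has cohomology $H^{r+1}(R,\bZ(r))[p^n]$ in degree $r$. In degree $i>r$ its cohomology is the middle term of
\[ 0\lra H^i(R,\bZ(r))/p^n\lra H^i(R,\bZ/p^n(r))\lra H^{i+1}(R,\bZ(r))[p^n]\lra0. \]
All these groups are killed by $p^{2w(\delta(X))}$ by Lemma \ref{lem6}.

(2) By (1), we have a map $\bZ/p^n(r)_\Zar\to R\varepsilon_*\fT_n(r)$. We must show that it is bijective on $\cH^i$ for $i\le r$, and that its source lies in degrees $\le r$. On $X_K$ this is Fact \ref{fact2-1}\,(3) and (4).

Let $A$ be the local ring at a point of $Y$, so that $w(\dim(A))=0$. By Theorem \ref{thm5}\,(2), $H^i(A,\bZ/p^n(r))=0$ for $i>r$. The map $H^i(A,\bZ/p^n(r))\to H^i(\fT_n(r)(A))$ commutes with the maps to $H^i(G_n(r)(A))$. It is bijective for $i<r$ by Lemma \ref{lem2}\,(2) and Fact \ref{fact2-2}\,(1), and for $i=r$ by Theorem \ref{thm5}\,(3).
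\end{pf*}

\begin{pf*}{Proof of Corollary \ref{cor1-3}}
Sheafifying Lemma \ref{lem2}\,(2), we get an exact sequence on $Y_\et$
\[ 0\lra i^*\cH^q(\bZ/p^n(q)_\et)\lra M_n^q\overset{\partial}{\lra}\nu_{Y,n}^{q-1}\lra i^*\cH^{q+1}(\bZ/p^n(q)_\et). \]
By Fact \ref{fact2-2}\,(1), $FM_n^q$ is $i^*\cH^q(\fT_n(q))$. Hence $\mathrm{Ker}(\partial)/FM_n^q$ is the $q$-th cohomology sheaf of the cone of $\gamma$, and $\mathrm{Coker}(\partial)$ embeds into the $(q+1)$-st. The assertion follows from Theorem \ref{thm1-1}\,(1).
\end{pf*}

\begin{exmp}\label{ex6}
{\rm Assume that the residue field of $O_K$ is algebraically closed. Let $g\in O_K[x,y,z]$ be a cubic form whose reduction defines an ordinary elliptic curve $C$, and put
\[ X:=\Spec\big(O_K[x,y,z]/(g-\pi)\big). \]
This is a regular threefold, and $Y$ is the affine cone over $C$. We show that $M_1^2$ is not generated by symbols, for any $p$.

Let $R$ be the strict henselization of $X$ at the vertex. The ring $R/\pi$ is a normal domain, so $R[1/p]^\times=R^\times\times\pi^\bZ$. The residues of symbols in $M_1^2$ are therefore the forms $\dlog(u)$ with $u\in(R/\pi)^\times$.

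Take a divisor $D$ on $C$ whose class has order $p$, and a function $\varphi$ on $C$ with divisor $pD$. Then $\dlog(\varphi)$ is a section of $\nu^1_{Y,1}$, and it lifts to the stalk of $M_1^2$ by Corollary \ref{cor1-3}. If it were $\dlog(u)$, we would have $\varphi=uh^p$ for some $h$ in the fraction field of $R/\pi$. Restricting this equation to the exceptional curve $C$ of the blow-up of the vertex, we would find that $D$ is principal, a contradiction.}
\end{exmp}

\begin{rem}
{\rm The complexes $\tau_{\le r}R\varepsilon_*\fT_n(r)$ have products and pull-backs along arbitrary morphisms. By Fact \ref{fact2-1}\,(1), the Zariski hypercohomology of Bloch's complex on $X$ is given by the higher Chow groups. Theorem \ref{thm1-1}\,(2) therefore equips $\mathrm{CH}^*(X,*;\bZ/p^n)$ with products and pull-backs for regular $X$ of dimension $\le p+1$.}
\end{rem}

\end{document}
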